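\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\a{{\mathfrak a}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bG{{\bf G}}
\def\bT{{\bf T}}
\def\bV{{\bf V}}
\def\bZ{{\bf Z}}
\def\CA{{\cal A}}
\def\CB{{\cal B}}
\def\CH{{\cal H}}
\def\CO{{\cal O}}
\def\CR{{\cal R}}
\def\CY{{\cal Y}}
\def\SS{{\mathfrak S}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\bs{\backslash}
\def\vol{{\rm vol}}
\def\Gal{{\rm Gal}}
\def\ad{{\rm ad}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The number of distinct lengths in arithmetic locally symmetric spaces}
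\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
{\small We determine the growth of the number of distinct lengths of closed geodesics in a compact arithmetic locally symmetric space of any rank. The lattice need not be a congruence group. The proof compares the higher rank prime geodesic theorem with a class number formula for its weights. The law of mean multiplicities for hyperbolic manifolds follows.}

\tableofcontents

\newpage

\begin{center}{\bf Introduction}\end{center}

In an arithmetic manifold many closed geodesics have the same length. Let $N(T)$ be the number of distinct lengths not exceeding $T$. The modular surface has about $e^T/T$ closed geodesics of length at most $T$, but their lengths are $2\,{\rm arcosh}(t/2)$ with integers $t\ge3$, so that
$$
N(T)\ \sim\ e^{T/2}.
$$
This degeneracy lies behind the unusual eigenvalue statistics of arithmetic surfaces \cite{BGGS,LS}. The law $N(T)\sim c\,e^{T/2}$ has been proposed for all arithmetic Fuchsian groups \cite{BGGS,Bolte}, and the law $N(T)\sim c\,e^T$ in dimension three \cite{Marklof}. Outside special congruence groups, such as the Bianchi groups, these derivations assume that few traces are missing. See \cite{Bogachev} for recent work on the converse question.

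As far as we know, the exponent itself has been open in higher dimensions. For non-compact hyperbolic orbifolds there are upper bounds which come from counting Salem numbers \cite{BLMT,Greb}. In higher rank the number of characteristic polynomials is known to grow exponentially \cite{BCLM}, and the study of equal lengths in \cite{PR1} depends on Schanuel's conjecture.

Our result is as follows. Let $\Ga\bs X$ be a compact irreducible arithmetic locally symmetric space of rank $r$, with the Killing metric and with $\Ga$ in the identity component of the isometry group. For $r\ge2$ arithmeticity is automatic. Let $h$ be the volume entropy. Then
$$
N(T)\ \asymp\ T^{(r-1)/2}e^{hT/2}.
$$
If $\Ga$ is a congruence group, or if the underlying algebraic group satisfies the Margulis--Platonov conjecture, then
$$
N(T)\ \sim\ c\,T^{(r-1)/2}e^{hT/2},
$$
and $c>0$ depends only on the congruence closure of $\Ga$. That conjecture is a theorem except for some anisotropic groups of types ${}^2A_n$, ${}^{3,6}D_4$ and $E_6$. So the asymptotic law holds, for instance, for every compact orientable arithmetic hyperbolic surface and three-manifold.

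The starting point is Deitmar's prime geodesic theorem \cite{Deitmar}. He regards a regular closed geodesic as a point of the Weyl chamber and weights it by the volume of its flat. These weights add up to class numbers times regulators, and so the geometric count yields information on class numbers. We use the same relation in the other direction. A class number formula shows that the weight is spread almost evenly over the possible characteristic polynomials. Hence a set of geodesics which carries a positive part of the weight has many different polynomials. Pila's counting theorem shows that these give many different lengths. To obtain the constant, we prove that the conjugates of $\Ga$ under its commensurator cover almost all of its congruence closure. This last step is modelled on the theorem of Serre and Berger on Hecke operators for non-congruence groups \cite{Berger}.

Two cases are left open. For non-congruence lattices in the exceptional groups named above we obtain only the order of magnitude. Non-compact quotients are treated only when $\Ga$ is a congruence group.

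The appendix contains the consequence for mean multiplicities.

\section{The characteristic polynomials}\label{sec1}

Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Its symmetric space $X$ carries a positive multiple of the Killing metric. Let $\a$ be the Lie algebra of a maximal split torus $A$, let $r=\dim\a$, and let $\a^+$ be an open Weyl chamber. Let $\rho$ be half the sum of the positive roots, counted with multiplicity. Then $h=2\|\rho\|$. We put
$$
\nu(T)=T^{(r-1)/2}e^{hT/2}.
$$
The hyperbolic part of $g\in G$ is conjugate to $\exp H_g$ for a unique $H_g\in\overline{\a^+}$. A semisimple element $\ga$ of a lattice closes geodesics of length $\|H_\ga\|$. We let $N(T)$ be the number of values in $(0,T]$ obtained in this way.

Let $\Ga$ be an irreducible arithmetic lattice in $G$. It comes from a simply connected, absolutely almost simple group $\bG_0$ over a number field $F$. Put $\bG={\rm Res}_{F/\Q}\bG_0$ and let $\bZ$ be its center. There is a surjection $\bG(\R)\to G$ with compact kernel. Let $\bG(\Q)^+$ be the group of elements of $\bG(\R)$ whose image in $\bG^\ad$ is rational. By \cite{Borel}, $\Ga$ lies in the image of $\bG(\Q)^+$. We replace $\Ga$ by its preimage in this group, which does not change $N(T)$.

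The group $\Ga_1=\Ga\cap\bG(\Q)$ is normal and of finite index in $\Ga$. By strong approximation its closure $K$ in $\bG(\A_f)$ is compact and open. Put
$$
\Delta_1=\bG(\Q)\cap K,\qquad \Delta=\Delta_1\Ga.
$$
The lattice $\Delta$ is the \emph{congruence closure} of $\Ga$, and $\Ga$ is a \emph{congruence group} if $\Ga=\Delta$.

Let $\bT$ be a maximal $\R$-torus of $\bG$ containing a maximal split one, and let $W$ be the absolute Weyl group. We have $\bT(\R)=T_c\times A$ with $T_c$ compact. Order the roots compatibly with $\a^+$ and let $\omega_1,\dots,\omega_n$ be the fundamental weights. Their sum restricts to $\rho$ on $\a$. The fundamental characters define the Steinberg map \cite{Steinberg}
$$
\chi=(\chi_1,\dots,\chi_n):\ \bG\to\bV=\bT/W.
$$
Here $\bV$ is a vector space over $\Q$, and the Galois group permutes the coordinates. We think of $\chi(g)$ as the characteristic polynomial of $g$, as in \cite{FLN}. Put $V=\bV(\R)$. For $g\in\bG(\R)$ the vector $H_g$ depends only on $x=\chi(g)$. We denote it by $H(x)$ and put $\ell(x)=\|H(x)\|$. The discriminant is $D(\chi(t))=\prod_\alpha(1-\alpha(t))$, the product being taken over all roots.

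The lattices $\Ga$ and $\Delta$ meet the same finitely many cosets $\bG(\Q)g$, $g\in\Ga$. Fix one of them. Twisting by the cocycle $\sigma(g)g^{-1}\in\bZ$ gives a $\Q$-form $Y$ of the variety $\bG$ with $Y(\Q)=\bG(\Q)g$, and a $\Q$-form $\bV_Y$ of $\bV$. The real points are unchanged. The conjugation action of $\bG$ on $Y$ and the map $\chi:Y\to\bV_Y$ are defined over $\Q$. Let $\La=\La_Y$ be the set of points of $\bV_Y(\Q)$ whose coordinates are algebraic integers. It is a lattice in $V$ and a module over the ring of integers $\CO_F$. It contains $\chi(\Delta\cap Y(\Q))$, since the eigenvalues of elements of $\Delta$ are units.

Fix a closed round cone about the direction of $\rho$ which, apart from $0$, lies in $\a^+$. Let $\CR_T$ be the set of $H$ in this cone with $T/2\le\|H\|\le T$. An element $g$ with $H_g\in\a^+$ is conjugate into $\bT(\R)$. So
$$
\Omega_T=\{x\in\chi(\bG(\R)):H(x)\in\CR_T\}=\chi(T_c\exp\CR_T).
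$$
Volumes in $V$ are normalized so that $\La$ has covolume one.

\begin{lemma}\label{count}
\begin{enumerate}
\item There are $O(\nu(T))$ points $x\in\La\cap\chi(\bG(\R))$ with $\ell(x)\le T$. All but $o(\nu(T))$ of them lie in $\Omega_T$.
\item There are $c_Y,\delta>0$ such that $\vol(\Omega_T)\sim c_Y\nu(T)$ and, uniformly in $a\in\La$ and $q\ge1$,
$$
\#(\Omega_T\cap(a+q\La))=\vol(\Omega_T)\left(q^{-n}+O(e^{-\delta T})\right).
$$
\item On $\Omega_T$ we have $|D(x)|^{1/2}\ll e^{\rho(H(x))}$. For each $\eta>0$ there is $\kappa>0$ such that, for large $T$, at most $\eta\nu(T)$ points of $\La\cap\Omega_T$ satisfy $|D(x)|^{1/2}<\kappa e^{\rho(H(x))}$.
\end{enumerate}
\end{lemma}

\prf
Cut $\a$ into unit cubes. If $H\in\overline{\a^+}$ and $H(x)$ lie in the same cube, then $x$ lies in a box
$$
\CB(H)=\{x\in V: |x_k|\le c_0e^{\omega_k(H)},\ k=1,\dots,n\},
$$
where $c_0$ is a constant. This box has volume $\asymp e^{\rho(H)}$ and contains a fixed ball, so it contains $O(e^{\rho(H)})$ points of $\La$. By Laplace's method the integral of $e^\rho$ over $\{H\in\a^+:\|H\|\le T\}$ is asymptotic to a positive multiple of $\nu(T)$. The part outside $\CR_T$ is exponentially smaller. This proves (a).

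The Jacobian of $\chi$ on $\bT(\R)$ is a constant times $|D|^{1/2}$, see \cite[\S8]{Steinberg}. For $t\in T_c$ and $H\in\CR_T$ we have
$$
|D(\chi(te^H))|^{1/2}=(1+o(1))\,e^{\rho(H)}J(t),\qquad J(t)=\prod_{\alpha>0,\ \alpha|_\a=0}|1-\alpha(t)|.
$$
The function $J$ is continuous and almost everywhere positive. The fibres of $\chi$ in $T_c\exp\a^+$ are the orbits of the pointwise stabilizer of $\a$ in $W$. This gives the volume in (b), and the analogue of (c) for volumes.

It remains to pass from volumes to lattice points. Let $H\in\CR_T$. Then $\omega_k(H)\gg T$ if $\omega_k$ belongs to a non-compact factor of $\bG(\R)$, and $\omega_k(H)=0$ otherwise. By Dirichlet's theorem there is a unit of $\CO_F$ of absolute value $>1$ at all places which give compact factors. A suitable power $u$ of it turns $\CB(H)$ into a box all of whose sides are $\gg e^{2\delta T}$. Multiplication by $u$ preserves $\La$ and the volume. Every projection of $u\CB(H)$ to a proper subspace has volume $O(e^{\rho(H)-2\delta T})$.

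Now consider the part of $\Omega_T$, or of the set in (c), for which $H(x)$ lies in one cube. These sets and their affine images form a family definable in the o-minimal structure $\R_{\exp}$, see \cite{Wilkie}. So each of them, and each of their coordinate projections, meets any line in a bounded number of intervals. For such sets Davenport's lemma \cite{Dav} says that the number of lattice points differs from the volume by a bounded multiple of the sum of the volumes of the proper coordinate projections. Apply it after the map $x\mapsto u(x-a)/q$ and sum over the cubes.
\qed

The \emph{density} of a subset of $\La$ is the limit of its proportion in $\La\cap\Omega_T$. By (b), a subset of $\La\otimes\widehat\Z$ with boundary of measure zero cuts out a set whose density is its Haar measure. A closed null set cuts out a set of density zero. In particular, proper subvarieties have density zero.

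Let $F'\supset F$ be a finite Galois extension of $\Q$ over which $\bG$ splits and all elements of $\Ga$ are rational. If $\chi(t)$ lies in one of the lattices $\La_Y$, then the numbers $\la(t)$, $\la\in X^*(\bT)$, lie in a field of degree at most $k_0=|W|[F':\Q]$. Keeping $k_0$ fixed, we enlarge $F'$ so that it contains all roots of unity of degree at most $k_0^2$.

Let $x\in\La$ with $D(x)\ne0$. The fibre $Y_x$ is a homogeneous space of $\bG$. Its stabilizers define a $\Q$-torus $T_x$, whose character group is the weight lattice with a Galois action preserving the roots. The group $\Gal(\bar\Q/F')$ acts through $W$. We call $x$ \emph{generic} if its image is all of $W$. In this case $X^*(T_x)\otimes\Q$ is an absolutely irreducible module for $\Gal(\bar\Q/\Q)$. Indeed, its $W$-components are absolutely irreducible, pairwise non-isomorphic, and permuted transitively. We write $\psi_x$ for its character.

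\begin{lemma}\label{generic}
The non-generic points of $\La$ lie in a closed null subset of $\La\otimes\widehat\Z$ whose preimage in $Y(\A_f)$ is a null set.
\end{lemma}

\prf
Let $w\in W$ and let $p$ be a large prime which splits completely in $F'$. The regular points with Frobenius class $w$ form a proportion at least $1/(2|W|)$ of $\La/p\La$, and the same holds in $Y(\F_p)$. Hence the adelic points which have this type at no such prime form a closed null set. Take the union over $w$. A subgroup of $W$ meeting every conjugacy class equals $W$.
\qed

\section{The coincidences of lengths}\label{sec2}

Let $\Theta$ be the finite group of maps of $V$ induced by $t\mapsto z\sigma(t)$, where $z\in\bZ(\R)$ and $\sigma$ is an automorphism of the root system commuting with complex conjugation. These maps permute the coordinates and multiply them by roots of unity, so they are linear. They preserve $\Omega_T$ and the function $\ell$ on it. In this section points may come from any of the lattices $\La_Y$.

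\begin{theorem}\label{coinc}
For every $\eps>0$ there are only $O_\eps(e^{\eps T})$ pairs of generic points $x,x'\in\Omega_T$ with $\ell(x)=\ell(x')$ and $x'\notin\Theta x$.
\end{theorem}

We first treat pairs which satisfy a linear relation, by an argument close to the isogeny theorem of \cite{PR1}. The cocharacters of $A$ give $\a$ a rational structure, and the Killing form $\langle\cdot,\cdot\rangle$ is rational.

\begin{lemma}\label{linear}
Let $x,x'\in\Omega_T$ be generic with $\ell(x)=\ell(x')$. If $\langle v,H(x)\rangle=\langle v',H(x')\rangle$ for non-zero rational $v,v'\in\a$, then $x'\in\Theta x$.
\end{lemma}

\prf
Write $x=\chi(t)$ and $x'=\chi(t')$ with $t,t'\in T_c\exp\CR_T$. The map $\la\mapsto\la(t)$ from $X^*(T_x)\otimes\Q$ to $\bar\Q^\times\otimes\Q$ is Galois equivariant and non-zero. By irreducibility it is injective. The same holds for $t'$. The hypothesis says that the two images have a non-zero element in common, so they are equal.

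We obtain an equivariant isomorphism $\sigma$ of the rational cocharacter spaces such that $t'=\sigma(t)$ modulo torsion. Taking absolute values gives $\sigma H(x)=H(x')$. An absolutely irreducible module has only one invariant quadratic form up to scalars. So $\sigma$ multiplies the Killing form by a constant, which is $1$ because $\ell(x)=\ell(x')$.

The group $\Gal(\bar\Q/F')$ has image $W$ on both sides. Thus $\sigma$ normalizes $W$ and sends each root to a rational multiple of a root. Since $2$ and $3$ are not rational squares, the isometry $\sigma$ sends roots to roots. It commutes with complex conjugation by equivariance.

Finally $z=t'\sigma(t)^{-1}$ is a torsion point of $\bT(\R)$ with coordinates of degree at most $k_0^2$. These lie in $F'$. Applying $\Gal(\bar\Q/F')$ we see that $z$ is fixed by $W$. This means $\alpha^\vee(\alpha(z))=1$ for all roots $\alpha$. The coroots of a simply connected group are injective, so $z$ is central.
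\qed

\noindent{\bf Proof of Theorem \ref{coinc}:}
Use the exponentials of the simple restricted roots as coordinates on $A$. The set
$$
E=\{(a,a')\in A\times A:\|\log a\|=\|\log a'\|\}
$$
is definable in $\R_{\exp}$. A pair as in the theorem gives the point $(e^{H(x)},e^{H(x')})$ of $E$, whose coordinates are algebraic, of bounded degree, and of height $e^{O(T)}$. By Lemma \ref{linear} each point arises from at most $|\Theta|^2$ pairs.

Pila's theorem \cite{Pila} states that a definable set has $O_\eps(B^\eps)$ algebraic points of bounded degree and height at most $B$ outside its connected semialgebraic subsets of positive dimension. So, with $O_\eps(e^{\eps T})$ exceptions, our point lies in the closure of an analytic semialgebraic arc in $E$.

By Ax's theorem \cite{Ax}, logarithms of algebraic functions which are linearly independent over $\Q$ modulo constants are algebraically independent. Therefore the Zariski closure of the logarithm of the arc is a translate of a non-zero rational subspace $L\subset\a\times\a$. This translate contains $(H(x),H(x'))$, and the form $\|v\|^2-\|v'\|^2$ vanishes on it. For a non-zero rational $(v,v')\in L$ it follows that $\|v\|=\|v'\|\ne0$ and $\langle v,H(x)\rangle=\langle v',H(x')\rangle$. Lemma \ref{linear} gives $x'\in\Theta x$, contrary to our assumption.
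\qed

\section{The weights}\label{sec3}

Let $\ga\in\Delta$ with $H_\ga\in\a^+$. Its centralizer $\bG(\R)_\ga$ is the product of a conjugate of $A$ and a compact group, to which we give volume one. As in \cite{Deitmar}, the weight of $\ga$ is
$$
\la_\ga=\vol(\Delta_{1,\ga}\bs\bG(\R)_\ga).
$$
Fix a coset $Y(\Q)=\bG(\Q)g$. For $x\in\La\cap\Omega_T$ put
$$
w(x)=e^{-\rho(H(x))}\sum_{[\ga]}\la_\ga,
$$
where the sum runs over the $\Delta_1$-conjugacy classes in $\Delta\cap Y_x(\Q)$.

Let $B=Kg\subset Y(\A_f)$, so that $\Delta\cap Y(\Q)=B\cap Y(\Q)$. We call $x\in\La$ \emph{admissible} if $x\in\chi(B)$. For the modular group the function $w$ was analysed in \cite{BGGS,Peter}.

\begin{theorem}\label{weights}
\begin{enumerate}
\item The sum of $w(x)^2$ over the generic $x\in\La\cap\Omega_T$ is $O(\nu(T))$.
\item For every $\eta>0$ there is $\kappa>0$ such that, for large $T$, at most $\eta\nu(T)$ admissible $x\in\Omega_T$ satisfy $w(x)<\kappa$.
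\item The set $\chi(B)\subset\La\otimes\widehat\Z$ has positive measure and its boundary has measure zero.
\end{enumerate}
\end{theorem}

We begin with the local densities. Choose integral models and a large finite set $S$ of primes with $B=B_S\times\prod_{p\notin S}Y(\Z_p)$. Let $\omega_x$ be the quotient of an invariant volume form on $Y$ by the standard form on $\La$. It is an invariant form on $Y_x$, of degree $d=\dim\bG-n$. For $D(x)\ne0$ put
$$
\theta_p(x)=\int_{Y_x(\Z_p)}|\omega_x|_p\quad(p\notin S),\qquad
\theta_S(x)=\int_{Y_x(\Q_S)\cap B_S}|\omega_x|_S.
$$
Define $b_p(x)$ by $\#Y_x(\F_p)=p^d(1+b_p(x))$. It depends only on $x$ modulo $p$.

The semisimple elements of $Y_x(\F_p)$ form one conjugacy class, with connected centralizer $M$, and $M(\F_p)$ has $p^{\dim M-n}$ unipotent elements. Thus
$$
\#Y_x(\F_p)=p^{\dim M-n}\,\#\bG(\F_p)/\#M(\F_p),
$$
which gives $b_p(x)=O(1/p)$. The mean of $b_p$ is $O(p^{-2})$, because $\#Y(\F_p)=p^{\dim\bG}(1+O(p^{-2}))$. If $p\nmid D(x)$, then $M$ is a torus and
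\begin{equation}\label{good}
\theta_p(x)=1+b_p(x)=L_p(1,\psi_x)(1+O(p^{-2})).
\end{equation}

The map $\chi$ is flat and its fibres have rational singularities \cite{Steinberg,Hesselink}. For such a map between smooth varieties, Cluckers, Glazer and Hendel \cite[Theorem A]{CGH} show that the normalized number of points of a fibre modulo $p^k$ differs from that modulo $p$ by $O(1/p)$. The estimate is uniform in $k$, in the fibre, and in large $p$. Hence, for all $x$,
\begin{equation}\label{bad}
\theta_p(x)=1+O(1/p).
\end{equation}
We enlarge $S$ so that $\theta_p\ge1/2$ for $p\notin S$. Such a map also sends smooth compactly supported measures to measures with continuous density \cite[Theorem 3.4]{AA}, so $\theta_S$ is bounded.

Over the set $D\ne0$ the map $\chi$ is a submersion. So the compact set $\chi(B_S)$ is open there, and $\theta_S$ is positive and continuous on its regular part. Since $\chi(B)=\chi(B_S)\times\prod_{p\notin S}\La\otimes\Z_p$, this proves (c).

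For generic $x$ let
$$
\SS(x)=L(1,\psi_x)\prod_{p\notin S}\frac{\theta_p(x)}{L_p(1,\psi_x)}.
$$

\begin{lemma}\label{formula}
For generic $x\in\La\cap\Omega_T$ we have
$$
e^{\rho(H(x))}w(x)\ \ll\ |D(x)|^{1/2}\theta_S(x)\SS(x).
$$
Outside a set of density zero the reverse inequality holds as well.
\end{lemma}

\prf
The torus $T_x$ is anisotropic, so the group $C_x$ of Galois coinvariants of $X_*(T_x)$ is finite. Choose $f_\infty\ge0$ on $Y_x(\R)$ with all orbital integrals equal to $1$, and let $f=f_\infty\otimes1_B$. We evaluate
$$
\int_{\bG(\Q)\bs\bG(\A)}\ \sum_{y\in Y_x(\Q)}f(s^{-1}ys)\,ds
$$
in two ways. By strong approximation it is a fixed multiple of $\sum_{[\ga]}\la_\ga$. By the formulas of Weil and Ono, in the form given in \cite{BR}, it equals
$$
|C_x|\,L(1,\psi_x)\int_{\bG(\A)\cdot Y_x(\Q)}f\,|\omega_x|_\infty\prod_pL_p(1,\psi_x)^{-1}|\omega_x|_p.
$$
The number of real orbits is bounded. On each of them, the Weyl integration formula and the Jacobian of $\chi$ show that $|\omega_x|_\infty$ is a fixed multiple of $|D(x)|^{1/2}$ times the quotient measure. Extending the integral to $Y_x(\A)$ gives the upper bound. The lower bound follows if at least half of the mass lies on $\bG(\A)\cdot Y_x(\Q)$.

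We use the following facts. There is an exact sequence
$$
\bigoplus_vH^1(\Q_v,T_x)\to C_x\to\ker\Big(H^2(\Q,T_x)\to\prod_vH^2(\Q_v,T_x)\Big)\to0.
$$
If the last group vanishes, then $Y_x$ satisfies the Hasse principle \cite{Borovoi}. If $Y_x(\Q)\ne\emptyset$, then an adelic orbit contains a rational point precisely when its local invariants have sum zero in $C_x$, see \cite[\S3]{BR}.

By genericity $C_x$ is a quotient of the Weyl group coinvariants of the coroot lattice of $\bG_0$. These are generated by the simple coroots, with relations $\langle\alpha,\mu\rangle\alpha^\vee=0$ for $\mu$ in that lattice. So $C_x=0$, and we are done, unless $\bG_0$ has type $C_m$ with $m\ge1$.

In type $C_m$ we have $C_x=\{\pm1\}$. Over $F$ the torus is the norm one torus of a quadratic extension of an algebra of degree $m$. The norm to $F$ of the discriminant of this extension is, modulo squares,
$$
{\mathfrak d}(x)=\prod_{\alpha>0\ {\rm long}}(\alpha(t)-\alpha(t)^{-1})^2,
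$$
where $\alpha$ runs over roots of $\bG_0$. At a place $v$ of $F$, the map $H^1(F_v,\mu_2)\to C_x$ sends $u\in F_v^\times$ to the Hilbert symbol $(u,{\mathfrak d}(x))_v$.

The polynomial $\mathfrak d$ has a simple linear factor over $F'$, namely the value at $1$ of the characteristic polynomial in the standard representation. So at a large place $v$ split in $F'$ it has valuation one with probability $\gg1/Nv$. The sum of these probabilities diverges. Hence, outside a set of density zero, ${\mathfrak d}(x)$ has odd valuation at some odd place $v$ not above $S$. Then the first map in the exact sequence is onto. Moreover, an element of $\bG_0^\ad(\CO_v)$ whose class in $H^1(F_v,\mu_2)$ is a non-square unit preserves $B$ and the measure, and changes the invariant. So exactly half of the mass has invariant zero.
\qed

The next lemma rests on the work of Stark \cite{Stark}. Similar estimates appear in \cite{CLZ}.

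\begin{lemma}\label{Lone}
Let $E/\Q$ be a Galois extension of bounded degree with $|d_E|\le Z$, where $Z\ge3$. Let $\psi$ be a non-trivial irreducible character of its group with rational values. Then
$$
\log L(1,\psi)\ \le\ \sum_{p\le Z}\frac{\psi(p)}p+O(1).
$$
Equality holds, with another $O(1)$, unless $\psi$ is quadratic and $L(s,\psi)$ has a real zero above $1-c/\log Z$. Here $c>0$ is any fixed constant.
\end{lemma}

\prf
By \cite[Lemma 3]{Stark}, $\zeta_E$ has at most one zero $\beta$ within $1/(4\log Z)$ of $1$, and it is real and simple. By \cite[Theorem 3]{Stark} it belongs to a quadratic character $\psi_\beta$, and for a subfield $k$ the order $e_k$ of $\zeta_k$ at $\beta$ is $1$ or $0$ according as $k$ contains the field of $\psi_\beta$ or not. All zeros of $\zeta_k$ are zeros of $\zeta_E$.

Put $s_0=1+1/\log Z$. The Hadamard product gives $\sum_z{\rm Re}\,(s_0-z)^{-1}\ll\log Z$, where $z$ runs over the non-trivial zeros of $\zeta_k$. For $1\le s\le s_0$ and $z\ne\beta$ we have $|s_0-z|\le5|s-z|$. Hence the logarithmic derivative of $(s-1)\zeta_k(s)(s-\beta)^{-e_k}$ is $O(\log Z)$ on $[1,s_0]$.

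By Artin's theorem $\psi$ is a rational combination of permutation characters, with bounded coefficients. Therefore
$$
\log L(1,\psi)=\log L(s_0,\psi)+\langle\psi,\psi_\beta\rangle\log\frac{1-\beta}{s_0-\beta}+O(1).
$$
The middle term is $\le0$, and it is omitted if there is no $\beta$. The Euler product gives $\log L(s_0,\psi)=\sum_{p\le Z}\psi(p)/p+O(1)$.
\qed

\begin{lemma}\label{moments}
Let $g_p$ be real functions on $\La/p\La$ of size $O(1/p)$ and mean $O(p^{-2})$. Let $Z=e^{c_1T}$ with $c_1$ fixed. Then $\exp\sum_{p\le Z}g_p(x)$ has bounded mean on $\La\cap\Omega_T$.
\end{lemma}

\prf
The function is $O(T^{c_2})$ for some $c_2$. Fix an integer $k>2c_2$. By Lemma \ref{count}(b), a function of period $q\le e^{\delta T/2n}$ has the expected mean, up to $O(e^{-\delta T/2})$ times its supremum.

The primes $p\le\sqrt T$ give a function of period $e^{O(\sqrt T)}$, whose exponential has mean $\prod_p(1+O(p^{-2}))+o(1)$. The primes $p>e^{\delta T/4nk}$ contribute $O(1)$ to the sum. Let $\Sigma$ be the sum over the remaining primes. Expanding $\Sigma^{2k}$, we see that its mean agrees, up to an exponentially small error, with the mean for independent residues. The latter is $O(T^{-k/2})$ by Hoeffding's inequality. So $|\Sigma|\le1$ outside a proportion $O(T^{-k/2})$ of the points, and these points contribute $O(T^{c_2-k/2})$.
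\qed

\noindent{\bf Proof of Theorem \ref{weights}:}
Choose $Z=e^{c_1T}$ larger than the integer $|D(x)|$ and than the discriminant of the splitting field of $T_x$, for all generic $x\in\Omega_T$. By (\ref{good}), (\ref{bad}) and Lemma \ref{Lone},
$$
\log\SS(x)\ \le\ \sum_{p\le Z,\ p\notin S}b_p(x)+O\Big(1+\sum_{p\mid D(x)}\frac1p\Big).
$$
The condition $p\mid D(x)$ has probability $O(1/p)$. So Lemma \ref{moments} shows that $\SS^2$ has bounded mean. With Lemmas \ref{formula} and \ref{count}(c) this proves (a).

The last display is an equality unless $\psi_x$ is quadratic with an exceptional zero. This requires $n=1$. By the Landau--Page theorem there is then at most one such character for each $T$, provided $c$ is small. Its field has $O(T)$ units of height $e^{O(T)}$, so only $O(T)$ points $x$ are affected. On the other generic points $\SS^{-1}$ has bounded mean by Lemma \ref{moments}. Thus $\SS$ is small only on a small proportion of the points. The same holds for $\theta_S$ on the admissible points, by continuity, and for $|D|^{1/2}e^{-\rho}$ by Lemma \ref{count}(c). Now (b) follows from Lemmas \ref{generic} and \ref{formula}.
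\qed

\section{The congruence kernel}\label{sec4}

The Margulis--Platonov conjecture, written (MP), asserts that every non-central normal subgroup of $\bG_0(F)$ is open in the topology given by the finite places where $\bG_0$ is anisotropic. It is known except for certain anisotropic groups of types ${}^2A_n$, ${}^{3,6}D_4$ and $E_6$, see the appendix of \cite{RS}. We assume (MP) throughout this section.

Take the arithmetic subgroups of $\bG(\Q)$ as a base of neighbourhoods of $1$ in $\bG(\Q)^+$, and let $\hat G^+$ be the completion. The closure $\hat G$ of $\bG(\Q)$ is an open normal subgroup. It maps onto $\bG(\A_f)$, and the kernel is the \emph{congruence kernel} $C$. The closures $\hat\Ga$ and $\hat\Delta$ are the profinite completions of $\Ga$ and $\Delta$, and $\hat\Delta=C\hat\Ga$. Let $U$ be the union of the conjugates of $\hat\Ga$ under $\bG(\Q)^+$. It is open and invariant under conjugation by $\hat G^+$.

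\begin{theorem}\label{cover}
The closed set $\hat\Delta\setminus U$ has Haar measure zero.
\end{theorem}

Two lemmas precede the proof. By a \emph{progression} we mean a set $\Sigma$ which consists of almost all finite places of $F$ splitting completely in some finite Galois extension containing $F'$. Put $G_v=\bG_0(F_v)$ and $K_v=\bG_0(\CO_v)$. We always omit enough places so that, for $v\in\Sigma$, the group $\bG_0$ is split over $\CO_v$ and $K_v$ is perfect. Let $T_v$ be a split maximal torus over $\CO_v$, and let $G_\Sigma$ be the restricted product of the $G_v$, $v\in\Sigma$.

\begin{lemma}\label{CSP}
Let $\Sigma$ be a progression and let $K'$ be a compact open subgroup of the finite adelic points outside $\Sigma$. Let $\CH$ be the preimage of $K'\times G_\Sigma$ in $\hat G$. Every continuous homomorphism from $\CH$ to a profinite group is trivial on $C$.
\end{lemma}

\prf
Prasad and Rapinchuk \cite[Theorem B]{PR2} prove, under (MP), that every subgroup of finite index in a $\Sigma$-arithmetic group is a congruence subgroup. See also \cite{Rap}. Apply this to $\CH\cap\bG(\Q)$. A continuous homomorphism to a finite group is then trivial on the rational points of the preimage of some $K''\times G_\Sigma$. These points are dense in that preimage, which contains $C$.
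\qed

Let $\tau$ be a one-dimensional character of $C$ fixed by $G_\Sigma$, and put $\mu=\tau(C)$. The preimage of $G_v$ in $\hat G$, taken modulo $\ker\tau$, is a central extension $E_v$ of $G_v$ by the finite group $\mu$. We recall the structure of such extensions for $v$ prime to $|\mu|$, see \cite{Moore,Matsumoto}. They are classified by the characters $\eps_v$ of the multiplicative group of the residue field with values in $\mu$, and $\eps_v=1$ corresponds to the split extension. The action of $\bG_0^\ad(F_v)$ on $G_v$ lifts uniquely to an action on $E_v$ which is trivial on $\mu$. Let $\beta$ be a long root and let $t\in T_v^\ad(F_v)$ be such that $\beta(t)$ is a uniformizer. Steinberg's relations show that
\begin{equation}\label{symbol}
t\mbox{ multiplies every lift of }\beta^\vee(u),\ u\in\CO_v^\times,\mbox{ by }\eps_v(u)^{\pm1}.
\end{equation}

\begin{lemma}\label{meta}
If $\eps_v=1$ for all $v$ in a progression contained in $\Sigma$, then $\tau=1$. In any case $\tau$ is fixed by $\hat G^+$.
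\end{lemma}

\prf
We may assume that the progression is $\Sigma$ itself. Choose $\CH$ as in Lemma \ref{CSP} fixing $\tau$. Since the $G_v$ are perfect, their splittings are unique and commute with each other. The extension $\CH/\ker\tau$ splits over some compact open subgroup of $\bG(\A_f)$. For almost all $v$ the two splittings agree on the perfect group $K_v$. So we obtain a continuous splitting over $G_\Sigma$, whose image is normal by uniqueness. The quotient of $\CH/\ker\tau$ by this image is profinite and contains $\mu$. By Lemma \ref{CSP}, $\mu$ is trivial.

For $s\in\hat G^+$ the conjugate character $s\tau$ is also fixed by $G_\Sigma$. It has the same $\eps_v$ as $\tau$, because the adjoint action lifts to $E_v$. The first part, applied to $s\tau/\tau$, gives $s\tau=\tau$.
\qed

\noindent{\bf Proof of Theorem \ref{cover}:}
Let $\ph$ be the indicator function of $U$. For an irreducible representation $\tau$ of $C$ put
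$$
\ph_\tau(y)=\dim\tau\int_C\overline{{\rm tr}\,\tau(c)}\,\ph(cy)\,dc,\qquad
a_\tau(y)=\int_C|\ph_\tau(cy)|^2\,dc.
$$
There are countably many $\tau$. The function $a_\tau$ is defined on $\hat G^+/C$, and
$$
\sum_\tau a_\tau(y)\le1,\qquad a_{s\tau}(sys^{-1})=a_\tau(y)\quad(s\in\hat G^+).
$$
It suffices to show that $a_\tau=0$ almost everywhere on $\hat\Delta$ for $\tau\ne1$. For then $\ph$ is essentially constant on almost every coset $Cy\subset\hat\Delta$, and the constant is $1$ because $Cy$ meets the open set $\hat\Ga$.

Suppose that $\tau\ne1$ and that $a_\tau>0$ on a subset $\CA$ of positive measure in some coset $Kg\subset\hat\Delta/C$. Let $\Sigma$ be a progression of sufficiently large places. For $v\in\Sigma$ an embedding $F'\to F_v$ makes $g$ an element of $K_v$. So each $y\in Kg$ has components $y_v\in K_v$, and these are independent and uniformly distributed.

\medskip
\emph{Step 1: $\tau$ is a character.}
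With probability at least $1/(2|W|)$ the element $y_v$ is conjugate into $T_v(\CO_v)$. By independence, for almost every $v\in\Sigma$ this happens for some $y\in\CA$. A conjugate of $T_v(F_v)$ then commutes with $y$ and so preserves the summable function $\tau'\mapsto a_{\tau'}(y)$. As $a_\tau(y)>0$, a subgroup of finite index in this torus fixes $\tau$.

The stabilizer of $\tau$ in $\bG(\A_f)$ is open. An open non-compact subgroup of $G_v$ equals $G_v$, by a theorem of Tits \cite{Prasad}. After removing finitely many places from $\Sigma$ we find that $\tau$ is fixed by a group $\CH$ as in Lemma \ref{CSP}. This group acts by conjugation on the finite group $C/\ker\tau$, and by that lemma $C$ acts trivially. So $\tau$ is one-dimensional.

By Lemma \ref{meta} we may now work in $\hat G^+/\ker\tau$, where $\mu=\tau(C)$ is central. The function $\ph_\tau$ is a bounded class function on this group, and $\ph_\tau(\zeta y)=\zeta\ph_\tau(y)$ for $\zeta\in\mu$.

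\medskip
\emph{Step 2: Choice of a coset and of a conjugating element.}
Let $\eta>0$ be small. By martingale convergence there is an open normal subgroup $K^*$ of $\hat\Delta/\ker\tau$ with $K^*\cap\mu=1$, a coset $y_0K^*$ above $Kg$, and a number $z$, such that the mean of $|\ph_\tau-z|$ on $y_0K^*$ is less than $\eta$. Here $|z|$ is bounded below independently of $\eta$. We identify $K^*$ with its image $K_P\times\prod_{v\notin P}K_v$, where $P$ is a finite set of places. We take $P$ to contain the even places, the places of bad reduction, and those at which $g$ is not integral.

We claim that there are arbitrarily large $v\in\Sigma$ with $\eps_v\ne1$ for which there exists $s\in\hat G^+$ as follows. The image of $s$ in $\bG^\ad(\A_f)$ is trivial at $P$, integral outside $P\cup\{v\}$, and equal at $v$ to an element $t$ as in (\ref{symbol}).

If the type is not $C_m$, then some coroot pairs with $\beta$ to $1$. So $t$ can be taken in $T_v(F_v)$, and $s$ is any lift of it to $\hat G$. In type $C_m$, including $A_1$, let $v$ split completely in a suitable ray class field. Then $v$ has a totally positive generator $\varpi$ which is a square at all places of $P$. By the Hasse principle for $\bG_0$, the class of $\varpi$ in $H^1(F,\mu_2)$ comes from $\bG_0^\ad(F)$. Being trivial at the infinite places, it comes from $\bG(\Q)^+$. Multiplying by an element of $\hat G$ we get $s$, with $t$ the value at $\varpi$ of the minuscule coweight. In both cases the available places form a progression. By Lemma \ref{meta} infinitely many of them have $\eps_v\ne1$. This proves the claim.

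\medskip
\emph{Step 3: The contradiction.}
Let $\CY$ be the set of $y\in y_0K^*$ with $y_v\in T_v(\CO_v)$, equipped with its invariant probability measure. The function $\ph_\tau$ is invariant under conjugation by $K_v\subset K^*$. By the Weyl integration formula, the integral of $|\ph_\tau-z|$ over those $y\in\CY$ for which $y_v$ has regular reduction is at most $|W|\eta$. The other points have measure $O(1/Nv)$. So the mean of $|\ph_\tau-z|$ on $\CY$ is $O(\eta+1/Nv)$.

Conjugation by $s$ preserves the image of $\CY$ in $Kg$, together with its measure. We can therefore write
$$
sys^{-1}=e(y)\,y',\qquad e(y)\in\mu,\quad y'\in\CY,
$$
where $y\mapsto y'$ preserves the measure. Then $\ph_\tau(y)=e(y)\ph_\tau(y')$. It follows that the mean of $|z|\,|1-e(y)|$ is $O(\eta+1/Nv)$.

On the other hand, (\ref{symbol}) gives $e(y\beta^\vee(u))=e(y)\eps_v(u)^{\pm1}$. Since $\eps_v\ne1$, we have $e(y)\ne1$ on at least half of $\CY$. This is impossible for small $\eta$ and large $v$.
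\qed

\section{The asymptotic law}\label{sec5}

We can now state the main theorem.

\begin{theorem}\label{main}
Let $\Ga$ be an irreducible arithmetic lattice in $G$.
\begin{enumerate}
\item If $\Ga$ is cocompact, then $N(T)\asymp T^{(r-1)/2}e^{hT/2}$ for large $T$.
\item Assume that $\Ga$ is a congruence group, or that $\Ga$ is cocompact and $\bG_0$ satisfies (MP). Then, outside a set of density zero, every admissible point lies in $\chi(\Ga)$, and
$$
N(T)\ \sim\ c\,T^{(r-1)/2}e^{hT/2}
$$
as $T\to\infty$. For a given metric, the constant $c>0$ depends only on the congruence closure of $\Ga$.
\end{enumerate}
\end{theorem}

The geometric input consists of a lower and an upper bound for the total weight. The lower bound comes from the following theorem of Deitmar \cite{Deitmar}. A version with error term is proved in \cite{DL}.

\begin{theorem}\label{PGT}
Let $\Ga'$ be a torsion-free cocompact lattice in $G$. Let $\alpha_1,\dots,\alpha_r$ be the positive multiples of the simple restricted roots whose sum is $2\rho$. With a suitable normalization of Haar measure, the sum of $\vol(\Ga'_\ga\bs G_\ga)$ over the conjugacy classes with $H_\ga\in\a^+$ and $e^{\alpha_k(H_\ga)}\le T_k$ for all $k$ is asymptotic to $T_1\cdots T_r$ as all $T_k\to\infty$.
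\end{theorem}

Let $Q=\{H\in\a:0<\alpha_k(H)\le1\mbox{ for all }k\}$. Taking differences, we see that the classes with $H_\ga\in H+Q$ have total weight $\asymp e^{2\rho(H)}$, uniformly for $H\in\CR_T$ and large $T$. The upper bound uses the sets on which Deitmar's test functions are supported.

\begin{lemma}\label{null}
Let $\Delta$ be cocompact and let $E\subset\hat\Delta$ be a closed null set invariant under conjugation. Then
$$
\sum_{[\ga]\subset E\cap\Delta,\ H_\ga\in\CR_T}\la_\ga e^{-\rho(H_\ga)}=o(\nu(T)),
$$
where the sum runs over $\Delta_1$-conjugacy classes.
\end{lemma}

\prf
Let $\bG(\R)=K_\infty NA$ be an Iwasawa decomposition, let $M$ be the centralizer of $A$ in $K_\infty$, and let $N_1$ be a compact neighbourhood of $1$ in $N$. For $H\in\CR_T$ let $f$ be the indicator function of the set of all elements
$$
kn\,ma\,(kn)^{-1},\qquad k\in K_\infty,\quad n\in N_1,\quad m\in M,\quad \log a\in H+Q.
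$$
Its orbital integral at any $\ga$ with $H_\ga\in H+Q$ is $\gg\vol(N_1)$. Integrate $\sum_{\ga\in E\cap\Delta}f(s^{-1}\ga s)$ over the compact space $\Delta_1\bs\bG(\R)$. This gives
$$
\sum_{[\ga]\subset E\cap\Delta,\ H_\ga\in H+Q}\la_\ga\ \ll\ \#(E\cap\Delta\cap Le^HL)
$$
for a fixed compact set $L$.

Given $\eta>0$, cover $E\cap\Delta$ by at most $\eta[\Delta:\Delta']$ cosets of a normal subgroup $\Delta'$ of finite index. Let $O$ be a fixed small symmetric neighbourhood of $1$. The number of points of a coset $\ga_0\Delta'$ in $Le^HL$, multiplied by $\vol(O)^2$, is at most the integral over $OLe^HLO$ of a matrix coefficient of the images of $O$ and $\ga_0O$ in $\Delta'\bs\bG(\R)$. By the Howe--Moore theorem this coefficient tends to $\vol(O)^2/\vol(\Delta'\bs\bG(\R))$. The domain of integration has volume $O(e^{2\rho(H)})$. So for large $T$ the right hand side above is $O(\eta e^{2\rho(H)})$, with a constant independent of $\eta$. Multiply by $e^{-\rho(H)}$ and sum over translates of $Q$ covering $\CR_T$.
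\qed

\noindent{\bf Proof of Theorem \ref{main}:}
The upper bound $N(T)\ll\nu(T)$ follows from Lemma \ref{count}(a).

For the lower bound in (a), choose a torsion-free subgroup $\Ga'\subset\Ga_1$ of finite index, and take the coset $Y=\bG$. The total weight of the classes of $\Ga'$ above a point $x$ is $\ll e^{\rho(H(x))}w(x)$. Theorem \ref{PGT} therefore gives
$$
\sum_{x\in\chi(\Ga')\cap\Omega_T}w(x)\ \gg\ \int_{\CR_T}e^{\rho(H)}\,dH\ \gg\ \nu(T).
$$
By Lemmas \ref{generic} and \ref{null} the non-generic points contribute $o(\nu(T))$. The Cauchy--Schwarz inequality and Theorem \ref{weights}(a) show that $\chi(\Ga')\cap\Omega_T$ contains $\gg\nu(T)$ generic points. Remove the $O_\eps(e^{\eps T})$ points which occur in Theorem \ref{coinc}. Among the rest, each length is taken at most $|\Theta|$ times. This proves (a).

We turn to (b) and fix any coset $Y$. If $\Ga=\Delta$, then $w(x)>0$ implies $x\in\chi(\Ga)$. So the first assertion follows from Theorem \ref{weights}(b), whose proof did not use cocompactness.

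In the other case let $x\notin\chi(\Ga)$. No element of $\Delta$ above $x$ is conjugate under $\bG(\Q)^+$ to an element of $\Ga$. Since $\hat\Ga\cap\bG(\Q)^+=\Ga$, all these elements lie in $\hat\Delta\setminus U$. Theorem \ref{cover} and Lemma \ref{null} give
$$
\sum_{x\in\La\cap\Omega_T,\ x\notin\chi(\Ga)}w(x)=o(\nu(T)).
$$
For each $\kappa>0$, therefore, only $o(\nu(T))$ of these points have $w(x)\ge\kappa$. Theorem \ref{weights}(b) again gives the first assertion.

Now let $\CA$ be the set of admissible points from all cosets. It contains $\chi(\Ga)$ and depends only on $\Delta$. For $x\in\CA$ put $n(x)=\#(\Theta x\cap\CA)$. By the first assertion, Lemma \ref{count}(a), Lemma \ref{generic} and Theorem \ref{coinc},
$$
N(T)=\sum_{x\in\CA\cap\Omega_T}\frac1{n(x)}+o(\nu(T)).
$$
The rational structures $\bV_Y(\Q)$ of different cosets are different, because $\bZ$ acts faithfully on $\bV$. Two different rational structures on $V$ intersect inside a proper subspace. So, outside finitely many proper subspaces, the following holds. The group $\Theta$ acts freely, each point of $\CA$ belongs to only one $\La_Y$, and for $x\in\La_Y$ we can have $\vartheta x\in\La_{Y'}$ only if $\vartheta\in\Theta$ maps $\bV_Y(\Q)$ onto $\bV_{Y'}(\Q)$.

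For such $\vartheta$ and $Y'$, Theorem \ref{weights}(c) shows that the admissibility of $\vartheta x$ is a condition on $x\in\La_Y\otimes\widehat\Z$ whose boundary has measure zero. Hence the function equal to $1/n(x)$ on the admissible points, and to $0$ elsewhere, agrees outside these subspaces with a Riemann integrable function on $\La_Y\otimes\widehat\Z$. Its integral $I_Y$ is positive, since $n(x)\le|\Theta|$. By Lemma \ref{count}(b) we conclude that $N(T)\sim c\,\nu(T)$ with $c=\sum_Yc_YI_Y$.
\qed

\appendix
\section{Appendix: Mean multiplicities}

Let $M$ be a compact orientable arithmetic hyperbolic manifold of dimension $d\ge2$. Let $\pi(T)$ be the number of its oriented closed geodesics of length at most $T$. The quotient $\pi(T)/N(T)$ is the mean multiplicity of the lengths up to $T$. For non-compact arithmetic orbifolds of dimension $d\ge4$, the lower bounds of \cite{BLMT,Greb} have the exponent $\lfloor d/2\rfloor-1$.

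\begin{theorem}
For large $T$ we have
$$
\frac{\pi(T)}{N(T)}\ \asymp\ \frac{e^{(d-1)T/2}}T.
$$
If $d\ne5,7$, or if $M$ is a congruence manifold, the ratio of the two sides tends to a positive limit.
\end{theorem}

\prf
Here $r=1$ and $h=d-1$, and $\pi(T)\sim e^{hT}/hT$ by \cite{Gangolli}. For $d\ne5,7$ the group $\bG_0$ has type $A_1$, type $B_m$, or type $D_m$ with $m\ge5$, so (MP) holds. Now apply Theorem \ref{main}.
\qed

\end{document}
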